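\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate,1]{label={(\arabic*)},itemsep=0pt}
\newcommand{\Ot}{\widetilde O}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Reach}{\operatorname{Reach}}
\newcommand{\Cand}{\operatorname{Cand}}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ \ }

\title{Fully Dynamic $s$-$t$ Vertex Connectivity\\ in Polylogarithmic Worst Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k$, we give a fully dynamic algorithm that decides whether two queried vertices are joined by $k$ internally disjoint paths, in polylogarithmic worst case update and query time. It is Monte Carlo and works against an adaptive adversary. A deterministic version takes $n^{o(1)}$ worst case time. To our knowledge, no subpolynomial worst case bound has been published for any $k\ge2$, and no subpolynomial amortized bound for any $k\ge3$.

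More generally, for any set of terminals the algorithm produces a vertex sparsifier of near-linear size that preserves all bounded-size multiway vertex and edge cuts. The main step shows that the repairs needed in a hierarchy of sparsifiers form chains whose length is bounded by the size of the cut, regardless of the number of levels.
\end{abstract}

\section{Introduction}

The dynamic algorithms in this paper offer four operations on an undirected graph:
\begin{enumerate}
\item $\op{preprocess}$: read the initial graph;
\item $\op{insert}(u,v)$: add an edge;
\item $\op{delete}(u,v)$: remove an edge;
\item $\op{query}(s,t)$: report whether $s$ and $t$ are joined by $k$ internally vertex-disjoint paths.
\end{enumerate}
An amortized bound controls the average cost of an operation. A worst case bound controls every single one, and is what we seek.

For $k=1$ this is dynamic connectivity. Polylogarithmic time is known in the amortized sense \cite{HLT01} and, with randomization, in the worst case \cite{KKM13,MPY26}. The deterministic worst case bound is $n^{o(1)}$ \cite{CGL20}.

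Higher \emph{edge} connectivity is also well understood. Jin and Sun \cite{JS21} answer $k$-edge connectivity queries deterministically in $n^{o(1)}$ worst case time for $k=(\log n)^{o(1)}$. Meierhans, Probst Gutenberg and Yeh \cite{MPY26} recently reached polylogarithmic worst case time for $2$-edge connectivity.

\emph{Vertex} connectivity has lagged behind. For $k=2$, amortized polylogarithmic time is known \cite{HLT01,HNRS25}, but even subpolynomial worst case time is posed as an open problem in \cite{MPY26}. For $k=3$ and $k=4$, sparsification gives $O(n)$ and $O(n\alpha(n))$ update time \cite{EGIN97}. We know of no published subpolynomial bound for any $k\ge 3$, even an amortized one. We treat all fixed $k$.

\begin{theorem}\label{thm:main}
Fix $k$. There is a fully dynamic $s$-$t$ $k$-vertex connectivity algorithm for graphs with $n$ vertices and at most $m$ edges, with $(\log n)^{O(k^4)}$ worst case update and query time and $(n+m)(\log n)^{O(k^4)}$ preprocessing time. Each answer is correct with high probability, also against an adaptive adversary, and a negative answer comes with a minimum separator. A deterministic version has $n^{o(1)}$ in place of $(\log n)^{O(k^4)}$.
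\end{theorem}

The theorem follows from a more general one. Let each vertex and edge be permanently labelled \emph{deletable} or not. A \emph{fault set} is a set of at most $c$ deletable vertices and edges.

\begin{theorem}\label{thm:sparsifier}
Fix $c$. With the guarantees of Theorem~\ref{thm:main} for $k=c+1$, the algorithm supports the following query. Given a vertex set $K$, in $|K|$ times the query time, it returns a graph $S$ with $K\subseteq V(S)$ and a set $A\subseteq V(S)$. The members of $A$ are deletable vertices and edges of the input, and include all deletable members of $K$. Moreover:
\begin{enumerate}
\item For every fault set $Z\subseteq A$, two vertices of $K\setminus Z$ are connected in $S-Z$ if and only if they are connected in the input graph minus $Z$.
\item For every fault set $Z$ there is $Z'\subseteq A$, with $|Z'|\le|Z|$ and $Z'\cap K=Z\cap K$, that separates every pair of $K$ separated by $Z$.
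\end{enumerate}
\end{theorem}

So the same data structure answers connectivity queries under $c$ vertex failures, and reduces multiway cut and multicut queries with $c$ deletions to instances of size $|K|\polylog n$. Labelling only the edges as deletable turns the $n^{o(1)}$ bound of \cite{JS21} into a randomized polylogarithmic one for every fixed cut size. Two limitations remain: the exponent depends on $k$, and the polylogarithmic bound needs randomness.

Like \cite{JS21}, we build a hierarchy of sparsifiers on expander decompositions. There, the repair of one level is an update to the next, so the cost is exponential in the number of levels. We send all repairs directly to the top. One repair may call for another, but we show that each further repair accounts for a new vertex of the cut. A second mechanism handles vertices of high degree, which are the main obstacle specific to vertex cuts.

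\subsection{Other related work}

\head{Neighboring dynamic problems} Global minimum edge cuts of small size are maintained in $n^{o(1)}$ worst case time in \cite{JST24}. Triconnectivity under insertions alone takes $O(\log^2n)$ worst case time \cite{CR26}. Vertex failure oracles \cite{DP20,LS22} handle one batch of failures in a fixed graph.

\head{Vertex sparsifiers} Cut covering sets were introduced by Kratsch and Wahlstr\"om \cite{KW20}. For cuts of bounded size, sets of linear size are known for edge cuts \cite{CDK21} and for two-sided vertex cuts \cite{SY22}. Our multiway version uses the ideas of \cite{CDK21}: split along balanced cuts, find one cut element per round, and compute the set greedily inside expanders.

\head{Techniques used in this paper} Sending reinstated edges to the top of a hierarchy is the device of \cite{HLT01,MP26,MPY26}. Certifying vertex connectivity by spanning forests of many vertex subsets comes from \cite{DK11,GMT15}. The passage from batches to worst case bounds follows \cite{NSW17,JS21}; we use persistence \cite{DSST89} to avoid its exponential number of copies.

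\head{Organization} Sections~\ref{sec:not} and~\ref{sec:tools} give notations and known tools, and Section~\ref{sec:over} describes the data structure. Section~\ref{sec:cover} proves that small covering sets exist. Sections~\ref{sec:drop} and~\ref{sec:close} present the two kinds of levels. Section~\ref{sec:batch} combines them into an online-batch algorithm, and Section~\ref{sec:full} proves the theorems.

\section{Notations}\label{sec:not}

Fix $c\ge1$. We work with a subdivision $G$ of the input. Every input vertex is a \emph{site}. An input edge $uv$ becomes a path $u,j,x,j',v$, where $x$ is a site that stands for the edge and $j,j'$ are \emph{joints}. Sites and joints are the \emph{nodes}. Thus $G$ is simple and bipartite, joints have degree at most $2$, and a fault set is a set of at most $c$ deletable sites.

We assume a fixed set of $N$ nodes, with unused nodes isolated, and that a deleted edge never returns. Section~\ref{sec:full} justifies this with $N=O(n+m)$. For a vertex set $Q$, we write $\mathcal N(Q)$ for its neighbors outside $Q$, and $\mathcal N[Q]=Q\cup\mathcal N(Q)$. A \emph{$\phi$-expander} is a graph of conductance at least $\phi$.

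Constants may depend on $c$. The notation $\Ot$ hides $(\log N)^{O(c^4)}$ in the randomized version and $N^{o(1)}$ in the deterministic one. The two versions differ only in the tools below.

\section{Review of Known Tools}\label{sec:tools}

\begin{theorem}[\cite{SW19,CGL20}]\label{thm:ed}
Given a graph with $\mu=O(N)$ edges and $\epsilon\ge1/\polylog N$, one can partition its vertices into clusters that induce $\phi$-expanders, with at most $\epsilon\mu$ intercluster edges. This is possible with $1/\phi=\operatorname{poly}(\epsilon^{-1}\log N)$ in time $\mu\operatorname{poly}(\epsilon^{-1}\log N)$ with high probability in $N$,\footnote{For small $\mu$, test the clusters by the power method and Cheeger's inequality, and repeat $O(\log N)$ times. This only squares $\phi$, up to a constant.} and deterministically with $1/\phi=N^{o(1)}$ in time $\mu N^{o(1)}$.
\end{theorem}

\begin{theorem}[\cite{MPS25}]\label{thm:prune}
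Let a $\phi$-expander with $\mu$ edges undergo up to $\phi\mu/\polylog\mu$ edge deletions. A deterministic algorithm handles each deletion in time $\phi^{-2}\polylog\mu$ and prunes at most that many vertices, so that the unpruned vertices always induce a $(\phi/\polylog\mu)$-expander.
\end{theorem}

We also prune any vertex that becomes isolated.

\begin{theorem}[\cite{MPY26,CGL20}]\label{thm:msf}
A minimum spanning forest of a fully dynamic graph on $N'$ vertices can be maintained in $\polylog N'$ worst case update time with high probability, and deterministically in $N'^{\,o(1)}$ worst case update time.
\end{theorem}

One instance with $\Ot(N)$ vertices hosts all our spanning forests, with parallel edges subdivided. We use distinct weights. The forests are then unique, so they reveal nothing about the coins of this algorithm, and a deletion brings in at most one replacement edge.

\begin{theorem}[Important separators \cite{Mar06,CLL09}]\label{thm:imp}
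Let a graph have positive integer vertex weights, and let $x\in T$. Call a connected set $P$ with $P\cap T=\{x\}$ \emph{important} if every connected $P'\supsetneq P$ with $P'\cap T=\{x\}$ has a strictly heavier neighborhood. At most $4^w$ important sets have a neighborhood of weight at most $w$.
\end{theorem}

This is the usual bound after attaching a sink to $T\setminus\{x\}$ and replacing a vertex of weight $j$ by $j$ twins.

\begin{fact}\label{fact:family}
Let $L=O(\log^2N)$, and let identifiers be integers below $N^{O(1)}$. There is a family $\mathcal W$ of $q=(\log N)^{O(c)}$ sets of identifiers such that, for any disjoint $S,Z$ with $|S|\le L+3$ and $|Z|\le c$, some $W\in\mathcal W$ contains $S$ and avoids $Z$.
\end{fact}
\begin{proof}
The differences between $S$ and $Z$ have $O(cL\log N)$ prime divisors in total. For each of the first $O(cL\log N)$ primes and each set of at most $c$ residues, take the identifiers whose residue is outside that set.
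\end{proof}

\section{Overview of Our Technique}\label{sec:over}

\head{The state} We maintain a subgraph $H\subseteq G$ of \emph{kept} edges, a set $R$ of \emph{open} sites, and a set $A\subseteq R$ of deletable sites called \emph{active}. All other nodes are \emph{closed}. The components of $H-R$ are the \emph{hubs}, and we maintain a spanning forest $F$ of $H-R$. The edges of $H$ at open sites are the \emph{ports}, and their joints are the \emph{feet}. The \emph{size} $r$ of the state is $|R|$ plus the number of ports. Initially $H=G$, all sites are open, and all deletable sites are active.

A query is answered on $H$ with the hubs contracted. This requires two properties. \emph{Soundness} says that a fault set inside $A$ separates open sites in $H$ only if it does so in $G$. \emph{Completeness} says that $A$ contains an optimal fault set.

\head{The skeleton} In each hub take the minimal subtree of $F$ that connects its feet. The feet and the branching nodes cut this subtree into paths, called \emph{segments}. The \emph{skeleton} $Y$ has as vertices the open sites, the feet, the branching nodes, and one new \emph{midpoint} per segment. Its edges are the ports and two half-edges from each midpoint to the ends of its segment. So $Y$ is simple, has at most $4r$ vertices and $5r$ edges, and every edge has an endpoint of degree at most $2$. Dynamic trees produce $Y$ in time $\Ot(r)$ \cite{AHLT05,HLT01}.

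The \emph{shadow} of a node is the node itself if it lies in $Y$, and the midpoint of its segment if it is an inner node of a segment. Other nodes have no shadow. The \emph{contact} of a node is its shadow, or else a foot of its hub if there is one. A later deletion \emph{damages} the port it deletes, or both half-edges of the segment it lies on. A path of $Y$ between two nodes that avoids damaged edges and the shadows of $Z$ lifts to a path in $G-Z$.

All memory is persistent, so we can keep a \emph{snapshot} of any state and later look up its hubs, shadows and contacts in time $\Ot(1)$.

\head{Rounds} A \emph{round} halves $r$ in time $\Ot(r)$ by creating two levels. Its \emph{closing level} closes most open sites, keeping a covering set in each piece of an expander decomposition of $Y$. Its \emph{dropping level} then removes most ports from $H$, keeping a sparse certificate. Dropping lowers the degrees of open sites, so that later rounds can close them. Levels are never rebuilt. An update only puts $\Ot(1)$ edges back into $H$ and activates $\Ot(1)$ sites.

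\head{Why repairs do not multiply} An optimal fault set can be pushed through the closing levels in order of creation. At each level, a member is either exchanged for sites that stay active, or it is stuck because it lies near an update, a terminal, or another stuck member. Stuck members belong to one fault set, so a chain of them has length at most $c$. It therefore suffices to activate everything within $c$ such steps of an update.

\head{Parameters} Let $L=O(\log^2N)$ bound the number of rounds and of batches of updates, and take $q$ from Fact~\ref{fact:family}. Set
\[
\rho=64q,\qquad \Theta=4L\rho(1+2qL),\qquad D=Cq\log N,\qquad D'=D+L\Theta,
\]
where $C$ is a large constant. Whenever a level is created, all closed nodes will have degree at most $D'$ in $H$.

\section{Warm-up: Existence of Small Covering Sets}\label{sec:cover}

Let $X$ be a graph with a set $T$ of \emph{boundary} vertices. The other vertices are \emph{interior}.

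\begin{definition}
A set $Z^*$ \emph{replaces} $Z$ if $Z^*\cap T=Z\cap T$, $|Z^*|\le|Z|$, and any two boundary vertices that are connected in $X-Z^*$ are connected in $X-Z$.
\end{definition}

This relation is transitive.

\begin{lemma}\label{lem:cover}
For every set $C_0$ of interior vertices there is $C_1\subseteq C_0$ of size $O(|T|)$ such that every $Z\subseteq C_0\cup T$ with $|Z|\le c$ is replaced by a subset of $C_1\cup T$.
\end{lemma}
\begin{proof}
It suffices to find $C_1\subseteq C_0$ of size $O(|T|)$ such that every such $Z\not\subseteq T$ has a replacement in $C_0\cup T$ with fewer than $|Z\setminus T|$ vertices outside $T\cup C_1$. We then add $C_1$ to $T$ and repeat, $c$ times in all. The case $T=\emptyset$ is trivial. Otherwise we prove $|C_1|\le g\max\{|T|-3c,1\}$ for a large constant $g$, by induction on $|T|$.

\emph{A balanced separation exists.} Suppose $X$ is the union of edge-disjoint subgraphs $X_1,X_2$ that meet in a set $S\subseteq C_0\cup T$ with $|S|\le c$, and that each has more than $3c$ boundary vertices outside $S$. Apply induction to $X_j$ with boundary $(T\cap V(X_j))\cup S$. Let $C_1$ consist of the two resulting sets and $S\setminus T$. The two boundaries have sizes in $(3c,|T|)$ with sum at most $|T|+2c$. Hence $|C_1|\le c+g(|T|-4c)\le g(|T|-3c)$.

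If $Z$ meets $S\setminus T$, it is its own replacement. Otherwise replace its part in a side where it has an interior vertex. The result replaces $Z$, as one sees by cutting paths at $S$.

\emph{No such separation exists.} Give weight $1$ to $C_0$, weight $c+1$ to $T$, and a prohibitive weight to all other vertices. For each $x\in T$, put into $C_1$ the interior neighbors of all important sets whose neighborhood has weight at most $c+4c(c+1)$. By Theorem~\ref{thm:imp}, $|C_1|=O(|T|)$.

Let $u\in Z\setminus T$. If $Z\setminus\{u\}$ replaces $Z$, we are done. Otherwise $u$ is adjacent to two components of $X-Z$ that contain boundary vertices. One of them, $Q$, contains at most $3c$, since $\mathcal N(Q)$ is not a balanced separation. Choose $x\in Q\cap T$ with a path to $u$ through $Q\setminus T$. Let $P$ be the set reachable from $x$ without entering $Z$ or another boundary vertex. Then $\mathcal N(P)$ contains $u$, at most $c$ interior vertices, and at most $4c$ boundary vertices.

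Take an important $P'\supseteq P$ whose neighborhood is no heavier. It is adjacent to all of $\mathcal N(P)\cap T$, and cannot afford another boundary neighbor. So it has no more interior neighbors than $P$, and they lie in $C_1$. Put
\[
Z^*=\bigl(Z\setminus(\mathcal N(P)\setminus T)\bigr)\cup\bigl(\mathcal N(P')\setminus T\bigr).
\]
Consider a path of $X-Z^*$ that meets $T$ exactly at its ends. If it meets $Z$, it does so inside $P'$. Its ends then lie in $\{x\}\cup(\mathcal N(P)\cap T\setminus Z)\subseteq Q$, so they are connected in $X-Z$. Thus $Z^*$ is the required replacement.
\end{proof}

\section{Dropping Levels}\label{sec:drop}

\subsection{Construction}

\begin{framed}
\noindent\textbf{Dropping Algorithm}
\begin{enumerate}
\item Compute $Y$. Greedily from the leaves, choose a set $M$ of at most $|V(Y)|/\rho$ closed nodes of $Y$, the \emph{cut points}, so that each component of $Y-R-M$ has at most $\rho$ vertices other than midpoints. These components are the \emph{elements}, and $R\cup M$ is the set of \emph{keys}.
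\item For each element $\tau$, order its neighboring keys, and designate one port to each open neighbor. Create a virtual edge $(u,v,\tau)$ for every two neighbors $u,v$.
\item For each $W\in\mathcal W$, start maintaining a spanning forest of the virtual edges $(u,v,\tau)$ whose three identifiers lie in $W$.
\item Keep the ports at cut points, and the designated ports from $\tau$ to $u$ and $v$ for every forest edge $(u,v,\tau)$. Drop all other ports from $H$.
\end{enumerate}
\end{framed}

This takes $\Ot(r)$ time, and the new size is at most
\begin{equation}\label{eq:drop}
(2q+2)(|R|+|M|).
\end{equation}
An element has at most $2\rho$ ports. A hub with ports but no cut point is \emph{simple}. It has one element, with which we identify it. Every simple hub starts out \emph{sealed}.

\subsection{Restoring edges}

Dropped edges return through the following operations. Adding to $H$ an edge that is already there, or that has left $G$, has no effect.

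\begin{framed}
\begin{description}[itemsep=0pt]
\item[$\op{restore}(e)$,] for a port $e$ of level $j$. Add $e$ to $H$. For each endpoint $y$ of $e$ and each $W\in\mathcal W$, run a \emph{chain} through the levels $i=j+1,j+2,\dots$: if $y$ lies in a sealed hub of level $i$ that has a neighbor in $W$, take the first such neighbor $w$, add the designated port to $w$ to $H$, and set $y\gets w$.
\item[$\op{touch}(y)$.] Unseal every simple hub, of any level, that contains $y$. Restore all ports of these hubs, whether or not they were sealed.
\item[$\op{flush}(y)$.] Touch $y$. At every level where $y$ was closed, restore all ports of the elements that contain or are adjacent to the shadow of $y$.
\item[$\op{open}(v)$.] Add $v$ to $R$ and touch it.
\item[$\op{activate}(v)$.] Open and flush $v$. Add it to $A$ if it is deletable.
\end{description}
\end{framed}

A flush adds $\Ot(1)$ edges. A touch adds at most $\Theta/2$ edges, a bound that does not depend on $D'$. Restoring an edge does not open its site.

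An update of $G$ is applied to $H$, and both endpoints are flushed. After a deletion, each level also removes from its forests the virtual edges of the element incident to a damaged edge. Whenever a replacement $(u,v,\tau)$ enters a forest, we flush a foot of $\tau$, if it has one. The $\Ot(1)$ flushed nodes are the \emph{seeds} of the update.

A \emph{history} is any sequence of updates, openings, activations and at most $L$ rounds, starting from the initial state. While a simple hub is sealed, none of its nodes is opened or incident to an update. This gives the following \emph{nesting property}.
\begin{quote}
A sealed hub keeps all its edges in $H$, and lies inside one hub of every level created while it is sealed. A touch that unseals it also unseals all these later hubs that are simple.
\end{quote}

\subsection{Soundness}

\begin{lemma}\label{lem:sound}
After any history, let $Z\subseteq A$ be a fault set. Two open sites $a,b\notin Z$ that are connected in $G-Z$ are connected in $H-Z$.
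\end{lemma}
\begin{proof}
Let $H^{(i)}$ be the kept graph just before level $i$ drops its ports. Call an element \emph{released} if some touch or flush has restored all its ports. A site of $Z$ that was closed at level $i$ has been activated since. So an unreleased element has no damaged edge, contains no shadow of $Z$, and has no adjacent cut point in $Z$. An unreleased simple hub is still sealed, and contains neither $a$, nor $b$, nor a site of $Z$.

\emph{Rerouting.} Let $\tau$ be an unreleased element of level $i$ with neighbors $u,v\notin Z$. Choose $W$ containing $u,v,\tau$ and avoiding the at most $c$ keys and elements that hold shadows of $Z$. The current forest of $W$ connects $u$ and $v$. Lifting the forest path gives a $u$-$v$ walk in $G-Z$ within $H^{(i)}$. Each port on it was kept by level $i$ or belongs to a released element.

\emph{The induction.} We transform an $a$-$b$ walk in $G-Z$ level by level. Before step $i$, it is a concatenation of \emph{ordinary} edges, which lie in $H^{(i)}$, and of \emph{shortcuts}. A shortcut is a subwalk consisting of a core edge, inserted or restored at some time $t$ after level $i$, prolonged at its ends by the jumps defined below. Its inner nodes are ignored. Initially the shortcuts are the edges inserted after level $1$. Step $i$ has four parts.
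\begin{enumerate}
\item Let $\tau$ be an unreleased simple hub with a neighbor outside $Z$, and let $w$ be the first such neighbor. Take a maximal ordinary subwalk inside $\tau$, possibly a single node. On each side it continues with a port of $\tau$ or with a shortcut. Prolong each such shortcut through $\tau$ and the designated port to $w$; this is a \emph{jump}. Both sides now lead to neighbors of $\tau$ outside $Z$. Replace the part between these neighbors by a rerouting walk. Do this for all such subwalks present at the start of the step. Other unreleased simple hubs have no port on the walk.
\item Let $xw$ be an ordinary dropped port of an unreleased element that is not a simple hub, with foot $x$. The element has an adjacent cut point $u\notin Z$. Go from $x$ to $u$ inside the element, and reroute from $u$ to $w$.
\item Every remaining ordinary dropped port belongs to a released element, so it is restored at a later time. Make it the core of a new shortcut.
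\item Every shortcut whose time $t$ precedes level $i+1$ becomes ordinary. At the last level, all shortcuts do.
\end{enumerate}

It remains to justify (4), by showing that all edges of a shortcut are in $H$ at time $t$. This is clear for the core. It holds for the edges inside the hubs that were jumped through, because these stay sealed. An inserted edge makes no jumps, since its ends are touched.

So consider one end of a restored core. Choose $W$ that avoids $Z$ and contains the at most $L$ sites at which its jumps arrive. Compare the jumps with the chain run for this end and $W$ at time $t$. Both start at the level after that of the core. They act alike at a level where the current node lies in no simple hub, or in one unsealed before $t$. They also act alike in a hub that is never unsealed: there, the first neighbor in $W$ is the first neighbor outside $Z$, if any.

The only other case is a hub that is sealed at time $t$ and unsealed later. The shortcut does not jump there. By nesting, every later simple hub created before $t$ that contains the node is released too, so the shortcut never jumps again. Hence the chain adds every port used by a jump.
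\end{proof}

We will apply this lemma to histories that never took place. For a round $i$ and a node $y$, let $B_i(y)$ consist of $y$ and the endpoints of all edges that $\op{flush}(y)$ would try to add in the snapshot at the start of round $i$. This set is computable in time $\Ot(1)$.

\begin{lemma}\label{lem:fork}
Continue from that snapshot with any updates, openings and activations, but no rounds. Every edge then added by touching or flushing $y$ has both ends in $B_i(y)$.
\end{lemma}
\begin{proof}
The restored ports depend only on $y$. A chain follows its course in the snapshot until it meets a hub that has been unsealed in the meantime. By nesting, it adds nothing after that.
\end{proof}

\section{Closing Levels}\label{sec:close}

Throughout this section, $(H_0,R_0,A_0)$ is the state at the start of the round, and $Y$ is its skeleton. The words open, closed and hub refer to this state, and midpoints count as closed.

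\subsection{Pieces}

\begin{lemma}\label{lem:pieces}
In time $\Ot(r)$ we can partition the edges of $Y$ into \emph{pieces}. Each piece $X$ has a \emph{body} $B\subseteq V(X)$ that induces a $\phi$-expander in $X$, with $1/\phi=\Ot(1)$. The body meets every edge of $X$, and its vertices have degree at most $D$ in $X$. Let $T(X)$ be the set of vertices of $X$ that are outside $B$ or in another piece. Then $\sum_X|T(X)|=O(r\log N/D)$.
\end{lemma}
\begin{proof}
We recurse on a set $E'$ of edges, starting with all. Remove the at most $2|E'|/D$ vertices of degree above $D$, and apply Theorem~\ref{thm:ed} with $\epsilon=1/D$. Every edge has an endpoint of degree at most $2$, so we can assign it to a cluster containing one of its ends.

If some cluster receives at least $|E'|/3$ edges, output them as a piece with that cluster as its body, and recurse on the rest. Otherwise group the clusters into two parts with at most $2|E'|/3$ edges each, and recurse on both.

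A vertex shared by the two parts, or lying in the output piece outside its body, is a removed vertex or an end of an intercluster edge. There are at most $4|E'|/D$ of these. The recursion has depth $O(\log N)$, and the bound follows.
\end{proof}

Choose $p=\Ot(1)$ such that in a body, also after pruning, every cut of at most $cD$ edges has a side with at most $p$ vertices. Put $s=(D+1)p+c$. A piece is \emph{large} if its body has at least $s_0$ vertices, where $s_0=\Ot(1)$ is sufficiently large and at least $10Ds$. Otherwise it is \emph{small}.

Let $X$ be large and $|Z|\le c$. At most $cD$ body edges meet $Z$. Without them, one component of the body has all but at most $p$ of its vertices. The component of $X-Z$ containing it is the \emph{giant}. At most $s$ vertices of $X$ lie outside the giant. We add $2s+1$ arbitrary vertices to $T=T(X)$, which preserves the bound of Lemma~\ref{lem:pieces}. Now \emph{the giants of any two such sets share a boundary vertex}.

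A \emph{pocket} is a connected set $Q$ with $|Q|\le s$ and $|\mathcal N(Q)|\le c$. Every component of $X-Z$ other than the giant is a pocket. The pockets containing a vertex $y$ can be listed in time $s^{O(c)}$: search from $y$ until $s+1$ vertices are seen or the search ends, branch on a seen vertex to put in $\mathcal N(Q)$, and repeat up to $c$ times.

A vertex of $X$ is \emph{light} if its degree in $X$ is at most $s+c+D'$. Interior vertices, closed vertices and members of pockets are light. Two vertices are \emph{near} if they are adjacent or lie in $\mathcal N[Q]$ for one pocket $Q$. In a small piece, we declare all vertices light and near each other. Let $\Ball(v,j)$ be the set reached from $v$ in at most $j$ nearness steps, where steps are taken only from light vertices. For $j=O(c)$ it is computable in time $\Ot(1)$. Between light vertices, lying in each other's ball is symmetric.

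\subsection{Computing the covering set}

A replacement is \emph{minimal} if no proper subset of it is a replacement.

\begin{lemma}\label{lem:local}
Let $X$ be large, $|Z|\le c$, and let $Z^*$ be a minimal replacement of $Z$. Each $u\in Z^*\setminus T$ lies in $\Ball(z,2)$ for some $z\in Z\setminus T$ in the same component of $X-(Z\cap T)$.
\end{lemma}
\begin{proof}
By minimality, some boundary vertices $x,y$ separated by $Z$ are connected in $X-(Z^*\setminus\{u\})$. One of them, say $x$, lies in a pocket of $X-Z$. This pocket has a neighbor $z\in Z\setminus T$, since $Z\cap T$ does not separate $x$ from $y$. The giant of $Z^*$ contains a boundary vertex of the giant of $Z$, so it does not contain $x$. Hence $x$ also lies in a pocket of $X-Z^*$, and this pocket is adjacent to $u$.
\end{proof}

A \emph{test} is a set $Z\subseteq\Ball(v,5c)\cap(A_0\cup T)$ with $|Z|\le c$, for an interior vertex $v$. By Lemma~\ref{lem:local}, a test has $\Ot(1)$ candidates for a minimal replacement. Each is checked in time $\Ot(1)$: in a large piece it suffices to consider the boundary vertices in those components of $X-Z$ that are pockets adjacent to $Z\setminus T$, and to check that each lies in a pocket of $X-Z^*$ whose boundary vertices were connected to it in $X-Z$. Small pieces are handled by brute force.

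\begin{framed}
\noindent\textbf{Closing Algorithm}
\begin{enumerate}
\item Compute $Y$ and its pieces. In each piece $X$, list all tests with their minimal replacements.
\item Let $C(X)$ be the set of interior vertices of $X$ in $A_0$. Scan it once. Discard a vertex if every test still has a minimal replacement inside $C(X)\cup T(X)$ afterwards.
\item Close every open site that lies in no $C(X)\cup T(X)$, and remove it from $A$.
\end{enumerate}
\end{framed}

With a counter per test, this takes time $\Ot(r)$. Every newly closed site is isolated or interior, so its degree is at most $D$.

No proper subset of the final $C(X)$ serves all tests. Lemma~\ref{lem:cover} with $C_0=C(X)$ and transitivity give a subset of size $O(|T(X)|)$ that does. So $|C(X)|=O(|T(X)|)$. For large enough $C$ in the definition of $D$, at most $r/(16q)$ sites stay open. In the dropping level that follows, $|M|\le4r/\rho=r/(16q)$. By \eqref{eq:drop}, \emph{a round reduces the size from $r$ to at most $r/2$}.

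\subsection{Edge deletions}

When an edge of a piece is damaged, we \emph{mark} its ends. In a large piece $X$ we do more. We maintain the \emph{live} graph $X^\circ$, obtained by removing the damaged edges and the body vertices pruned by Theorem~\ref{thm:prune}. After each deletion we mark:
\begin{enumerate}
\item the ends of all edges that have just left $X^\circ$;
\item the set $\mathcal N[Q]$, taken in $X^\circ$, for each pocket $Q$ of $X^\circ$ that contains such an end;
\item the next $\Ot(1)$ vertices of $X$ in a fixed order.
\end{enumerate}
The rate in (3) is chosen so that all of $X$ is marked before Theorem~\ref{thm:prune} runs out of deletions or half of the body is pruned. At that point we stop. A deletion costs time $\Ot(1)$.

\begin{lemma}\label{lem:mark}
Let $X$ be large and not entirely marked, and let $|Z|\le c$. Then $X^\circ-Z$ has one giant component. Every other component $Q$ is a pocket of $X$ and a component of $X-Z$, or else $Q$ and its neighbors in $X^\circ$ are all marked.
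\end{lemma}
\begin{proof}
The live body is a large expander, so every other component $Q$ is a pocket of $X^\circ$. If all edges of $X$ at $Q$ are live, the first alternative holds. Otherwise consider the last deletion that removed one of them. Right after it, $Q$ was a pocket of the live graph with its present neighbors, and rule (2) applied.
\end{proof}

\subsection{The exchange lemma}

For a node $x$, let $\Reach(x)$ consist of $x$ and the balls $\Ball(y,5c)$ in all pieces containing the contact $y$ of $x$. If there is no contact, or $y$ is an open boundary vertex, let $\Reach(x)=\{x\}$. The reach of a light marked vertex $y$ of $X$ is $\Ball(y,5c)$ in $X$. Each reach has size $\Ot(1)$, because a closed vertex lies in at most $D'$ pieces.

\begin{lemma}\label{lem:exchange}
Let $\Gamma$ arise from $H_0$ by removing the edges deleted since, and adding any edges. Let $K$ be a set of sites and $Z$ a fault set. Let $U$ contain $K$, $Z\setminus A_0$, and the ends of all removed and added edges. Suppose that this level closes a site $v\in Z$ that is in the reach of no member of $U$ and of no light marked vertex. Then there is a fault set $Z'$ such that:
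\begin{enumerate}
\item $|Z'|\le|Z|$, $v\notin Z'$, and $Z'\cap U=Z\cap U$;
\item the sites of $Z'\setminus Z$ stay active at this level;
\item members of $K$ that are connected in $\Gamma-Z'$ are connected in $\Gamma-Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $v\notin U$, so $v\in A_0$. If $v$ is isolated in $H_0$, it is isolated in $\Gamma$, and we simply remove it from $Z$. Otherwise it is interior to a piece $X$ with boundary $T$. By symmetry of balls, $\Ball(v,5c)$ contains no light marked vertex, and no closed or interior contact of $U$.

Let $Z_X$ be the set of shadows of $Z$ in $X$. Its members in this ball are therefore open sites, and the interior ones lie in $A_0$. As $|Z_X|\le c$, there is $j\le5c-5$ such that $Z_X$ avoids $\Ball(v,j+5)\setminus\Ball(v,j)$. In a small piece take $j=1$. The set $Z_0=Z_X\cap\Ball(v,j)$ is a test. Let $Z^*\subseteq C(X)\cup T$ be a minimal replacement, and put $Z'=(Z\setminus Z_0)\cup Z^*$.

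If $X$ is small, let $\Omega=V(X)\setminus(Z_0\cap T)$. If $X$ is large, let $\Omega$ consist of $Z_0\setminus T$, of $Z^*\setminus T$, of the pockets of $X-Z_0$ adjacent to $Z_0\setminus T$, and of the pockets of $X-Z^*$ adjacent to $Z^*\setminus T$. Here a pocket of $X-Z_0$ means a component other than the giant, and likewise for $Z^*$. By Lemma~\ref{lem:local}, $\Omega\subseteq\Ball(v,j+3)$. All vertices of $\Omega$ are light and unmarked, so all their edges are live.

\emph{Claim: nodes $a,b\in\mathcal N[\Omega]$ that are connected in $X-Z_0$ are connected in $\Gamma-Z$.}
If $X$ is small, it is undamaged and $Z_0=Z_X$, so this is clear. Let $X$ be large, and note that $a,b\in\Ball(v,j+4)$. If they lie in a pocket of $X-Z_0$, that pocket lies in $\Ball(v,j+5)$. It is undamaged and avoids $Z_X$, so a path in it lifts to $\Gamma-Z$.

Otherwise both lie in the giant of $X-Z_0$. Suppose $a$ lies in a component $Q$ of $X^\circ-Z_X$ other than the giant. The second alternative of Lemma~\ref{lem:mark} would mark a vertex of $\Omega$. So $Q$ is a pocket of $X$ with $\mathcal N(Q)\subseteq Z_X\cap\Ball(v,j+5)=Z_0$, which is a contradiction. Hence $a$ and $b$ lie in the giant of $X^\circ-Z_X$, and a path there lifts. This proves the claim.

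Call a hub \emph{inner} if it has a port and all its vertices in $Y$ lie in $\Omega\setminus T$. Let $\widehat\Omega$ consist of the nodes of the inner hubs and the open sites in $\Omega\setminus T$. A member of $U$ in $\widehat\Omega$ would have a closed or interior contact in $\Omega$. So $\widehat\Omega$ avoids $U$, and every edge of $\Gamma$ at $\widehat\Omega$ lies in $H_0$. The sets $Z$ and $Z'$ agree outside $\widehat\Omega$. This gives (1) and (2).

For (3), take a path of $\Gamma-Z'$ between members of $K$. Consider a maximal subpath inside $\widehat\Omega$, together with the nodes $a,b$ just before and after it. It suffices to connect $a$ and $b$ in $\Gamma-Z$. Replacing passages through inner hubs by tree paths gives an $a$-$b$ walk in $X-Z^*$.

We now find a boundary vertex that is connected to $a$ in both $X-Z_0$ and $X-Z^*$. If $a$ is an open site, let $a'=a$. Otherwise $a$ is a foot of a hub that is not inner. Follow the tree of this hub in $Y$ to the first vertex $a'$ outside $\Omega\setminus T$. This route consists of closed vertices, so it avoids $Z_0\cup Z^*$. In both cases $a'$ is adjacent in $X$ to $\Omega\setminus T$. If $a'\in T$, it is the vertex we want.

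Otherwise $a'\notin\Omega$, and $X$ is large. The component $J$ of $X-(Z_0\cap T)$ containing $a'$ meets $\Omega$. By Lemma~\ref{lem:local}, it contains a vertex of $Z_0\setminus T$. So the component of $a'$ in $X-Z_0$ is adjacent to $Z_0\setminus T$. It is not in $\Omega$, so it is the giant. The component of $a'$ in $X-Z^*$ is not in $\Omega$ either, so it is the giant of $Z^*$ or all of $J$. In the latter case it is too large to be a pocket, so again it is the giant. A boundary vertex common to both giants is the vertex we want.

Find such a vertex for $b$ as well. The two boundary vertices are connected in $X-Z^*$, hence in $X-Z_0$. So $a$ and $b$ are connected in $X-Z_0$, and the claim finishes the proof.
\end{proof}

\section{Online-Batch Algorithm}\label{sec:batch}

Write $\Reach_i$ for reach at the closing level of round $i$. For a node $y$, let $\Cand(y)$ be the set of sites in
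\[
\bigcup_{\text{existing rounds }i}\ \ \bigcup_{x\in B_i(y)}\Reach_i(x).
\]
It is computable in time $\Ot(1)$. We extend $\Cand$ to sets by taking unions. An \emph{event} is an update or a query.

\begin{framed}
\noindent\textbf{Online-Batch Algorithm}

\smallskip\noindent\emph{Preprocessing.} From the initial state, perform rounds until $r=0$.

\smallskip\noindent\emph{Event.}
\begin{enumerate}
\item For an update, carry it out as in Sections~\ref{sec:drop} and~\ref{sec:close}, and let $S_0$ be its seeds. For a query, let $S_0=K$.
\item Let $S_1$ consist of $\Cand(S_0)$ and the sites in the reach of the newly marked light vertices. Let $S_{d+1}=\Cand(S_d)$ for $1\le d<c$.
\item Activate every site in $S_0\cup\dots\cup S_c$.
\end{enumerate}

\noindent\emph{Batch.} Process each update as an event. While some closed site has gained at least $\Theta$ edges of $H$ during this batch, open it. Then perform rounds until $r=0$.

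\smallskip\noindent\emph{Query.} On a scratch copy, process $K$ as an event. Return $A$ and the graph $S$ formed by the ports and the open sites, with each hub contracted.
\end{framed}

\begin{lemma}\label{lem:time}
Over $O(\log N)$ batches, preprocessing takes time $\Ot(N)$, a batch of $\beta$ updates takes time $\Ot(\beta)$, and a query takes time $\Ot(|K|)$.
\end{lemma}
\begin{proof}
An update adds $\Ot(1)$ edges and activates $\Ot(1)$ sites, and a query does so for each member of $K$. Each opening in the loop of a batch is paid for by $\Theta$ added edges, and adds at most $\Theta/2$. So the loop at most doubles the number of added edges.

A site is closed with degree at most $D$, and stays closed only if it gains fewer than $\Theta$ edges per batch. This proves the degree bound $D'$. Opening a site costs $\Ot(1)$, plus $\Ot(1)$ per edge gained in the current batch. A batch starts with $r=0$, so it reaches $r=\Ot(\beta)$ before its rounds. Each round halves $r$. Thus the rounds cost $\Ot(\beta)$, and there are $O(\log^2N)$ of them overall.

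As for the exponent, $s$ and $D'$ are $(\log N)^{O(c)}$ in the randomized version. Balls have size $(\log N)^{O(c^3)}$, and both the tests and the sets $S_d$ raise this to a power $O(c)$.
\end{proof}

\begin{lemma}\label{lem:correct}
The output of a query has properties (1) and (2) of Theorem~\ref{thm:sparsifier}.
\end{lemma}
\begin{proof}
Property (1) follows from Lemma~\ref{lem:sound} and $H\subseteq G$.

For (2), let $G$ be the graph at the time of the query. We modify $Z$ while passing through the rounds in order of creation. We never increase $|Z|$, change $Z\cap K$, or reconnect a separated pair of $K$ in $G$. Each member of $Z$ is \emph{free} or \emph{frozen}, and the following holds at the start of round $i$.
\begin{itemize}[itemsep=0pt]
\item Free sites are active in the snapshot of round $i$.
\item A frozen site has a \emph{root}, which is an event after round $i$, and a \emph{depth} $d\ge 1$. It lies in the set $S_d$ of its root. If $d>1$, it has a frozen parent with the same root and depth $d-1$.
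\end{itemize}
Initially all members are free.

Suppose round $i$ closes a free site $v$. Consider the history that continues from the snapshot of round $i$ as follows. It carries out all later updates with their flushes only, activates the frozen sites, and opens $K$. Let $\Gamma$ be its final kept graph. The forests of its dropping levels evolve as in the real history, so its seeds are among the real ones. Let $U$ be the union of $B_i(y)$ over all frozen sites $y$ and all $y$ in the sets $S_0$ of events after round $i$. By Lemma~\ref{lem:fork}, $\Gamma$ and $U$ are as required in Lemma~\ref{lem:exchange}.

If $v$ is in the reach of a member of $U$ or of a light marked vertex, then either $v$ lies in $S_1$ of an event after round $i$, or $v\in\Cand(z)$ for a frozen $z$. Freeze $v$, with depth $1$ in the first case and as a child of $z$ in the second. The site $v$ and its ancestors are distinct members of $Z$. So its depth $d$ is at most $c$, and it lies in $S_d$.

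Otherwise, pass to the set $Z'$ of Lemma~\ref{lem:exchange}. It retains the frozen sites, and its new members are free. A pair of $K$ separated in $G-Z$ is separated in $\Gamma-Z$, and hence in $\Gamma-Z'$. All of $Z'$ is active in the auxiliary history. By Lemma~\ref{lem:sound}, the pair is separated in $G-Z'$.

Both steps reduce the number of free sites closed by round $i$, so eventually there are none. Now make free all frozen sites whose root precedes round $i+1$. They were activated by their root, and no site is closed between rounds. So the invariant holds for round $i+1$. After the last round, the same argument shows that all of $Z$ is active when the query is answered.
\end{proof}

\section{Fully Dynamic Algorithm for $s$-$t$ Vertex Connectivity}\label{sec:full}

We store the whole memory in a binary trie with path copying \cite{DSST89}. This costs a factor $O(\log N)$ in the worst case. A version of the data structure is then a pointer, and can be extended without being destroyed. The input graph is stored in the same way.

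\begin{proof}[Proof of Theorem~\ref{thm:sparsifier}]
Let $h$ be the least integer with $2^h\ge n+m$. For $0\le j\le h$ and each multiple $t$ of $2^j$, we compute a version $V(j,t)$ for the graph after $t$ input updates.

All $V(j,0)$ equal the preprocessed initial graph. For $t>0$, the version $V(h,t)$ is preprocessed from scratch. For $j<h$, let $t'$ be the largest multiple of $2^{j+1}$ that is at most $t-2^{j+1}$, or $0$ if that is negative. We obtain $V(j,t)$ from $V(j+1,t')$ by one batch, consisting of the $t-t'<2^{j+2}$ updates in between.

By Lemma~\ref{lem:time}, computing $V(j,t)$ takes time $\Ot(2^j)$. We spread this work over the next $2^j$ updates, except that $V(0,t)$ is computed at once. The version $V(j+1,t')$ is ready by time $t$, as needed. Only one computation per $j$ is running at any moment, so the worst case update time is $\Ot(1)$. A query at time $t$ uses $V(0,t)$, and Lemma~\ref{lem:correct} applies.

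Each version results from one preprocessing and at most $h$ batches, with fewer than $2^{h+2}$ updates in all. So $N=O(n+m)$ nodes suffice to give every inserted edge fresh nodes.

In the randomized version, an answer depends on polynomially many calls to Theorems~\ref{thm:ed} and~\ref{thm:msf}. Each call to the former uses fresh coins on an input that is already fixed. The outputs of the latter are unique. So all calls succeed with high probability, however the adversary reacts to earlier answers. A computation that exceeds its time budget, which requires a failure, is aborted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Label everything deletable, take $c=\max\{k-1,1\}$, and query $K=\{s,t\}$. By Menger's theorem, $s$ and $t$ are joined by $k$ internally disjoint paths exactly when no set of fewer than $k$ edges and other vertices separates them. By Theorem~\ref{thm:sparsifier}, if such a set exists, a minimum one is found by computing a minimum $s$-$t$ separator of $S$ within $A\setminus\{s,t\}$. This takes $k$ augmenting path searches in a graph of size $\Ot(1)$.
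\end{proof}

\end{document}
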